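\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{f^{\mathbf q}}
\newcommand{\fa}{f^{\mathbf a}}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The essential singularity of the Gaussian free field\\ with disordered pinning on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
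\maketitle

\begin{abstract}
We consider the discrete Gaussian free field on $\Z^2$ in a square-well potential with i.i.d.\ strengths. We prove that, at distance $\ell>0$ from the critical point, the quenched free energy lies between $\exp(-C/(\ell|\log\ell|))$ and $\exp(-c/(\ell|\log\ell|))$. This confirms and sharpens a conjecture of Lacoin. The upper bound holds under the minimal assumptions of Coquille and Mi\l o\'s. The lower bound uses a slightly stronger moment condition, and is false without some such condition.
\end{abstract}

\section{The model}

Let $\Lambda\subset\Z^2$ be a square. The Gaussian free field $\varphi$ vanishes outside $\Lambda$, and its law $\mu^0_\Lambda$ has density proportional to $\exp(-\frac18\sum(\varphi_x-\varphi_y)^2)$, the sum being over edges. Fix $a,b>0$. The environment $(e_x)$ is an i.i.d.\ family with law $\mathbb P$ such that
\begin{equation}\label{min}
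\E e_0=0,\qquad \E e_0^2=1,\qquad \E e^{be_0}<\infty .
\end{equation}
The set of contacts is $\cA=\{x\in\Lambda:|\varphi_x|\le a\}$. For $h\in\mathbb R$, the partition function and the quenched free energy are
\[
Z_\Lambda=\mu^0_\Lambda\Big[\exp\sum_{x\in\cA}(be_x+h)\Big],\qquad
\fq=\lim_{\Lambda\uparrow\Z^2}|\Lambda|^{-1}\E\log Z_\Lambda .
\]
The limit exists and is nonnegative \cite[Theorem 2.1 and Fact 2.3]{CM}. The annealed free energy $\fa\ge\fq$ is obtained by replacing $\E\log Z_\Lambda$ with $\log\E Z_\Lambda$. Put
\[
\ell=h+\log\E e^{be_0},\qquad \gamma_x=e^{be_x}/\E e^{be_0}.
\]
A contact at $x$ then has weight $e^\ell\gamma_x$, with $\E\gamma_x=1$, and $\fa>0$ exactly when $\ell>0$. We keep $a$, $b$ and $\mathbb P$ fixed and use $\ell$ as the parameter.

The main theorem of Coquille and Mi\l o\'s \cite{CM} says that $\fq<\fa$ for $\ell>0$, with a lower bound on the gap that is $o(\fa)$ as $\ell\downarrow0$. Lacoin \cite{Lac} later proved, under stronger moment assumptions, that for small $\ell>0$
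\begin{equation}\label{lacoin}
\exp(-\ell^{-20})\le \fq\le\exp(-|\log\ell|^{3/2}),
\end{equation}
and conjectured that $\fq=\exp(-\ell^{-1+o(1)})$. We determine the order of $\log\fq$.

\section{Results}

\begin{theorem}\label{main}
Assume \eqref{min}.
\begin{enumerate}
\item[(a)] There is $c>0$ such that, for all small $\ell>0$,
\[
\fq\le\exp\Big(-\frac{c}{\ell\,|\log\ell|}\Big).
\]
\item[(b)] Assume also that
\begin{equation}\label{mom}
\E\big[|e_0|^\alpha e^{be_0}\big]<\infty\quad\text{for some }\alpha>1.
\end{equation}
Then there is $C<\infty$ such that, for all small $\ell>0$,
\[
\fq\ge\exp\Big(-\frac{C}{\ell\,|\log\ell|}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Under \eqref{min} alone, $\fq>0$ if and only if $\ell>0$. Under \eqref{min} and \eqref{mom}, the contact density $\partial_\ell\fq$ (left or right derivative) satisfies both bounds of Theorem \ref{main}, with other constants.
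\end{corollary}

\begin{rem}\label{remark}\rm
\begin{enumerate}
\item In \eqref{mom}, $\alpha>1$ cannot be replaced by $\alpha<1$. If $\E[\gamma_0;\gamma_0>e^s]\ge1/s$ for all large $s$, then $\fq\le\ell^{-1}e^{-1/\ell}$ for small $\ell$, so that (b) fails. See Section \ref{last}.
\item Here is the picture behind the theorem. Contacts come in clusters, and a cluster of $k$ contacts needs a patch of environment of probability $e^{-\Theta(k)}$. When the contact density is $e^{-t}$, clusters much larger than $t$ must therefore be suppressed, at a cost of order one each. For every suppressed cluster there are about $t\log t$ contacts in smaller clusters. Gain and cost balance when $\ell\,t\log t\asymp1$.
\end{enumerate}
\end{rem}

\section{Related results and open problems}

\subsection{Homogeneous models}
The annealed model is the homogeneous one, for which $\fa\asymp\ell|\log\ell|^{-1/2}$; see \cite{BV,CM,Lac}. The factor $\log t$ in Remark \ref{remark} is a counterpart of a result of Cortines, Hartung and Louidor \cite{CHL}: extreme level sets of branching Brownian motion are larger, by a logarithmic factor, than the set of local maxima that carry them. We do not use that result.

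\subsection{Disordered models}
In dimension $d\ge3$, Giacomin and Lacoin showed that the quenched and annealed critical points agree \cite{GL1}, and that $\fq\sim\ell^2/(2\operatorname{Var}\gamma_0)$ when all exponential moments are finite \cite{GL2}. Pinning and wetting of solid-on-solid surfaces on a disordered substrate are studied in \cite{LacSOS,Choi}. For the planar free field, \eqref{lacoin} is to our knowledge the best previous result.

Several of our tools are borrowed. Lacoin \cite{Lac} already combines a multiscale decomposition with barrier estimates in the style of Bramson \cite{Bra}. His upper bound, like the argument of \cite{GLT}, rests on identifying atypical environments. We use the finite range decomposition of Bauerschmidt \cite{Bau}. Stochastic calculus in the scale parameter, with errors controlled by relative entropy, is in the spirit of \cite{BD,BG}. The main new ingredients are a test on the environment that extracts a fixed amount of information per contact (Lemma \ref{test}) and a count of the clusters that is sharp up to constants (Lemmas \ref{hot} and \ref{cell}).

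\subsection{Open problems}
\begin{itemize}
\item \textbf{The constant.} We expect $\ell\,|\log\ell|\,|\log\fq|$ to converge, the limit being the information carried by one contact of a large cluster. We do not prove this.
\item \textbf{Heavy tails.} The order of $\log\fq$ when \eqref{mom} fails is not determined here.
\item \textbf{Paths.} The proof of (b) suggests that the typical height of the interface is of order $1/(\ell|\log\ell|)$.
\end{itemize}

\section{Proofs}

Constants $c,C>0$ depend only on $a$, $b$ and $\mathbb P$, unless a subscript says otherwise. Throughout, $t$ is a large parameter and $L=\log t$. The volume tends to infinity with $t$ fixed. We multiply the field and $a$ by $\sqrt{2\pi}$, so that the covariance becomes $8\pi(-\Delta_\Lambda)^{-1}$.

\subsection{Decomposition of the field}

We recall the construction of \cite{Bau}. Let $F\ge0$ be an even Schwartz function with $F(0)>0$ and $\int_0^\infty rF(r)dr=4\pi$, whose Fourier transform is supported in $[-1,1]$. For $\mu=8\sin^2(\vartheta/2)$ put
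\[
k_r(\mu)=r\sum_{m\in\Z}F(r(\vartheta-2\pi m)).
\]
By Poisson summation, $k_r$ is a polynomial in $\mu$ of degree at most $r$. Since $\sum_m(\vartheta-2\pi m)^{-2}=2/\mu$, we have $\int_0^\infty k_r(\mu)dr=8\pi/\mu$. On $\Z^2$, the diagonal entry $v(r)$ of $k_r(-\Delta)$ is positive and is constant for $r\le1$. In Fourier variables $\vartheta=|p|/\sqrt2+O(|p|^3)$, which gives $v(r)=4/r+O(r^{-3})$.

Define $r_\tau$ by $\int_0^{r_\tau}v=\tau$, so that $r_\tau\asymp e^{\tau/4}$ for $\tau\ge1$. Let $K_\tau=k_{r_\tau}(-\Delta_\Lambda)/v(r_\tau)$. Then $\int_0^\infty K_\tau d\tau$ is the covariance of $\varphi$, and:
\begin{itemize}
\item[(K1)] $K_\tau(x,x')=0$ if $|x-x'|_1>r_\tau$. At distance more than $r_\tau$ from $\Lambda^c$, the kernel is translation invariant and $K_\tau(x,x)=1$.
\item[(K2)] On the eigenspace of $-\Delta_\Lambda$ with eigenvalue $\mu$, we have $0\le K_\tau\le C_me^{\tau/2}(1+e^{\tau/2}\mu)^{-m}$ for every $m$.
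\item[(K3)] The $l$-th differences of a field with covariance $K_\tau$ have variance at most $C_le^{-l\tau/2}$.
\end{itemize}
Property (K3) follows from (K2) by expanding in the sine eigenfunctions.

Let $(W_\sigma)$ be a standard Brownian motion in $\mathbb R^\Lambda$, with law $P$, and set
\[
\varphi^\tau=\int_\tau^\infty K_\sigma^{1/2}dW_\sigma,\qquad \varphi=\varphi^0 .
\]
Let $\cF_\tau$ be generated by $(\varphi^\sigma)_{\sigma\ge\tau}$. \emph{Time runs from large to small $\tau$}; martingales and stopping times refer to this direction.

A \emph{$\tau$-cell} is a square of the standard dyadic partition of $\Z^2$ whose side is the least power of two that is at least $e^{\tau/4}$. It has $\asymp e^{\tau/2}$ sites. We take $n=t$ in Section \ref{upper} and $n\asymp t$ in Section \ref{lower}. Let $\Lambda'$ be the union of the $n$-cells at distance more than $r_n+e^{n/4}$ from $\Lambda^c$. Removing the potential outside $\Lambda'$ changes $\E\log Z_\Lambda$ by $o(|\Lambda|)$. We do so, and from now on all sites and cells are in $\Lambda'$.

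Each path $(\varphi_x^\tau)_{\tau\le n}$ is a standard Brownian motion. Hence $P(x\in\cA\mid\cF_\tau)=p_\tau(\varphi^\tau_x)$, where $p_\tau(z)=\int_{-a}^ag_\tau(z-z')dz'$ and $g_\tau$ is the centred Gaussian density of variance $\tau$. For $\tau\ge1$ and $X=\tau-|z|$,
\begin{equation}\label{p}
c\,\tau^{-1/2}e^{-\tau/2+X-X^2/2\tau}\le p_\tau(z)\le C\tau^{-1/2}e^{-\tau/2+X-X^2/4\tau}.
\end{equation}

For $i\ge0$ and an $i$-cell $B$, let
\[
G_i(B)=1+\sup_{\sigma\in[i,i+1]}\max_B\Big(|\varphi^\sigma-\varphi^{i+1}|+e^{i/4}|\nabla(\varphi^\sigma-\varphi^{i+1})|\Big).
\]
This variable is independent of $\cF_{i+1}$. On a square $B$ of side $m$ we have the discrete Sobolev inequality
\begin{equation}\label{sob}
\max_B|f|^2\le C\sum_{l=0}^2m^{2l-2}\sum_B|\nabla^lf|^2 .
\end{equation}
With (K3) and Doob's inequality it gives $EG_i(B)\le C$. Gaussian concentration then gives
\begin{equation}\label{G}
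P(G_i(B)\ge s)\le Ce^{-cs^2}.
\end{equation}

The next lemma is deterministic. It lets us pass from one site reaching a barrier to a whole cell being close to it.

\begin{lemma}\label{cover}
Let $y_\tau(x)=\Upsilon(\tau,\varphi_x^\tau)$, where $\Upsilon$ is $2$-Lipschitz in each variable. Suppose that $y_\tau(x)\le0$ with $\tau\in[i_0,i_0+1)$. Suppose also that $i_1-i_0$ is a positive integer and that $e^{i_1/4}|\nabla\varphi^{i_1}|\le e^{(i_1-i_0)/8}$ on the $i_1$-cell of $x$. Then, for some $i\in\{i_0,i_0+1,\dots,i_1-1\}$, the $i$-cell $B$ of $x$ satisfies
\[
G_i(B)\ge e^{(i-i_0)/8}\qquad\text{and}\qquad G_i(B)\ge c\max_By_{i+1}.
\]
\end{lemma}

\begin{proof}
Write $G_k$ for the value at the $k$-cell of $x$, and choose $i$ maximising $G_ie^{-i/8}$. Then $G_i\ge e^{(i-i_0)/8}$, and $G_k\le G_ie^{(k-i)/8}$ for every $k$. Summing over $k\le i$ gives $|\varphi_x^\tau-\varphi_x^{i+1}|\le CG_i$. The oscillation of $\varphi^{i+1}$ on $B$ is at most $C\sum_{k>i}e^{(i-k)/4}G_ie^{(k-i)/8}\le CG_i$, where the term $k=i_1$ accounts for $\varphi^{i_1}$. Finally $i+1-\tau\le1+8\log G_i$.
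\end{proof}

We shall also use the operator
\[
\cL V=\tfrac12V_{yy}+V_y+\tfrac12V-V_\tau .
\]
If $y_\tau=\varphi_x^\tau-\tau+\beta$, then $e^{-\tau/2}V(\tau,y_\tau)$ has drift $e^{-\tau/2}\cL V$. Two identities will be useful:
\begin{equation}\label{ident}
\cL(e^{-y}w)=e^{-y}\big(\tfrac12w_{yy}-w_\tau\big),\qquad
\cL V^\kappa=\kappa V^{\kappa-1}\cL V+\tfrac{\kappa-1}2V^\kappa\big(\kappa V_y^2/V^2-1\big).
\end{equation}

\subsection{Proof of Theorem \ref{main}(a)}\label{upper}

Define two laws for the pair (field, environment), by their densities with respect to $P\otimes\mathbb P$:
\[
\tilde P:\ \prod_{x\in\cA}\gamma_x,\qquad\qquad Q:\ Z_\Lambda^{-1}e^{\ell|\cA|}\prod_{x\in\cA}\gamma_x .
\]
Under $\tilde P$ the field has law $P$. Given the field, the $e_x$ are independent, and their law is tilted by $\gamma_x$ on $\cA$. Under $Q$ the environment has law $\mathbb P$. The relative entropy of $Q$ with respect to $\tilde P$ is
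\begin{equation}\label{H}
H=\ell E_Q|\cA|-\E\log Z_\Lambda .
\end{equation}
All our errors will be measured by
\[
\cH=H+e^{-t/2}|\Lambda|+t^{-2}E_Q|\cA| .
\]

\begin{proposition}\label{prop}
For all large $t$ and all $\ell$, we have $E_Q|\cA|\le CtL\,\cH$.
\end{proposition}

This implies Theorem \ref{main}(a). Indeed, absorbing the last term of $\cH$ gives $E_Q|\cA|\le C_0tL(H+e^{-t/2}|\Lambda|)$. Choose $t$ with $C_0\ell tL=1$. Then \eqref{H} gives $\fq\le e^{-t/2}$, and $t\asymp1/(\ell|\log\ell|)$.

\subsubsection{Entropy estimates}

We repeatedly use the inequality $E_QY\le H+\log\tilde Ee^Y$.

\begin{lemma}\label{ent}
\begin{enumerate}
\item[(a)] Let $\tau\le\tau'$. For each $\tau'$-cell $B$, let $f_B\in[0,M]$ be a function of $\cF_\tau$, of $(\varphi^\sigma_x)_{\sigma\le\tau,\,x\in B}$ and of $(e_x)_{x\in B}$. Put $\bar f_B=\tilde E[f_B\mid\cF_\tau]$. Then, for $s\ge1$,
\[
E_Q\sum f_B\le e^sE_Q\sum\bar f_B+CMH/s,\qquad E_Q\sum\bar f_B\le2E_Q\sum f_B+CMH .
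\]
The same holds for sums over $i$ in a progression of step one and over $i$-cells $B$, if $f_{i,B}$ is a function of $\cF_{i+1}$ and $G_i(B)$, and $\bar f_{i,B}=\tilde E[f_{i,B}\mid\cF_{i+1}]$.
\item[(b)] For $s\ge1$, the $Q$-expected number of $\tau$-cells $B$ with $e^{\tau/4}\max_B|\nabla\varphi^\tau|\ge s$ is at most $CH/s^2+Ce^{-cs^2}|\Lambda|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (K1), the cells split into a bounded number of classes, within each of which the $f_B$ are conditionally independent. The conditional expectations of $e^{sf_B/M}$ and $e^{-f_B/M}$ are at most $\exp(e^s\bar f_B/M)$ and $\exp(-\bar f_B/2M)$. Apply the entropy inequality to each class. For several scales, condition successively.

(b) Talagrand's inequality \cite{Tal} says that a law of relative entropy $H$ with respect to a standard Gaussian vector can be coupled to it with mean square distance at most $2H$. So under $Q$ we can write $\varphi^\tau=\varphi'+f$, where $\varphi'$ has the $P$-law of $\varphi^\tau$, $f=(\int_\tau^\infty K_\sigma d\sigma)^{1/2}w$ and $E|w|^2\le2H$. By (K2) and odd reflection, $\sum|\nabla^lf|^2\le Ce^{-(l-1)\tau/2}|w|^2$ for $l=1,2,3$. Applying \eqref{sob} to $\nabla f$ gives $\sum_Be^{\tau/2}\max_B|\nabla f|^2\le C|w|^2$. The variable $e^{\tau/4}\max_B|\nabla\varphi'|$ has Gaussian tails, as in \eqref{G}.
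\end{proof}

Taking $f_B=|\cA\cap B|$ in (a), we obtain:
\begin{equation}\label{crude}
\text{each of }E_Q|\cA|\text{ and }E_Q\sum_xp_\tau(\varphi^\tau_x)\text{ is at most $C$ times the other, plus }Ce^{\tau/2}H.
\end{equation}

Given $\beta\ge0$, define for $\tau>\beta$
\[
y_\tau(x)=|\varphi^\tau_x|-\tau+\beta,\qquad \av V_\tau=e^{-\tau/2}E_Q\sum_xV(\tau,y_\tau(x)).
\]
Let $l(x)$ be the local time of $y(x)$ at $0$, and let $\lambda(d\tau)=\frac12e^{-\tau/2}E_Q\sum_xl(x)(d\tau)$.

\begin{lemma}\label{ito}
Let $\beta<\tau_0<\tau_1\le t$. Let $V(\tau,y)$ be continuous, independent of $y$ for $y\le0$, and $C^{1,2}$ with bounded derivatives on each side of $y=0$. If $\cL V\ge\epsilon V_y^2+g$ for $y\neq0$, then
\[
\av V_{\tau_0}\ge\av V_{\tau_1}+\int_{\tau_0}^{\tau_1}\av g_\tau d\tau+\int_{\tau_0}^{\tau_1}V_y(\tau,0+)\lambda(d\tau)-CH/\epsilon .
\]
The same holds if each site is followed between two stopping times of its own.
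\end{lemma}

\begin{proof}
Apply the It\^o--Tanaka formula to $\sum_xe^{-\tau/2}V(\tau,y_\tau(x))$. The absolute value causes no extra term, because $V_y=0$ near $\varphi^\tau_x=0$. By (K2), the $\tilde P$-martingale part $M$ has bracket $[M]\le C\sum_x\int e^{-\tau/2}V_y^2d\tau$. The entropy inequality gives $E_Q(-sM-\frac12s^2[M])\le H$. Take $s=2\epsilon/C$.
\end{proof}

The next lemma bounds the contacts that come from far above the level $|\varphi^J|=J-\beta$ by those that come from near it.

\begin{lemma}\label{tail}
Let $J\le t$ be large and $0\le\beta\le2\sqrt J$. Then
\[
E_Q\sum_xp_J(\varphi^J_x)\one_{y_J(x)\ge0}\le Ce^\beta J^{-1/2}\Big(\av{e^{-y}\one_{0\le y\le\sqrt J}}_J+\cH\Big).
\]
\end{lemma}

\begin{proof}
For $\tau\in[J,t]$ let $s=7J+\tau$ and $s'=\epsilon_0J+\tau-J$, with $\epsilon_0$ a small constant. Let $V=0$ for $y\le0$, and $V=e^{-y}w$ for $y\ge0$, where
\[
w=J(y+1)s^{-3/2}e^{-(y+1)^2/2s}-2Jy\,s'^{-3/2}e^{-y^2/2s'}-m,\qquad m=Js^{-3/2}e^{-(y+1)^2/2s-y/2}.
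\]
Then $w(\tau,0)=0$ and $w_y(\tau,0)\le\frac32Js^{-3/2}-2Js'^{-3/2}<0$. The first two terms of $w$ solve the heat equation, and
\[
\tfrac12m_{yy}-m_\tau=\Big(\frac18+\frac{y+1}{2s}+\frac1s\Big)m\ge\frac m8 .
\]
Since $cs\le s'\le s$, we have $|w|+|w_y|\le CJs^{-3/2}(1+y)^2e^{-y^2/2s}$, and so $V_y^2\le Ce^{-y}m$. Thus $\cL V\le-cV_y^2$. Lemma \ref{ito}, applied to $-V$, gives $\av V_J\le\av V_t+CH\le C\cH$.

At $\tau=J$ we have $w\ge-C$ for $y\le\sqrt J$ and, if $\epsilon_0$ is small, $w\ge ce^{-y^2/8J}$ for $y\ge\sqrt J$. On the other hand, \eqref{p} gives $p_J\le Ce^\beta J^{-1/2}e^{-J/2}e^{-y-y^2/8J}$.
\end{proof}

\subsubsection{A test on the environment}

Put $j=\frac32L$, and call the $3L^2$-cells \emph{blocks}.

\begin{lemma}\label{test}
There are variables $Y(B)$, indexed by blocks, depending only on $(\varphi_x,e_x)_{x\in B}$ and satisfying $0\le Y(B)\le|\cA\cap B|$, such that:
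\begin{enumerate}
\item[(a)] $E_Q(Y(B)-t)_+\le2e^{-t}$;
\item[(b)] for every $\cF_j$-measurable union $\mathcal R$ of blocks,
\[
E_Q\sum_{x\in\mathcal R}p_j(\varphi^j_x)\one_{|\varphi^j_x|\le j-\sqrt j}\le CE_Q\sum_{B\subset\mathcal R}Y(B)+Ct\cH .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the test.} Let $\xi_x=\one_{\gamma_x>1}-\mathbb P(\gamma_0>1)$ and $\kappa=\E[\gamma_0\xi_0]\in(0,1]$. Let $\sigma_0$ be a large integer, fixed below independently of $t$. Call the $\sigma_0$-cells \emph{base cells}, and let $v_0$ be their volume. Put $q=c_1/\sqrt{\sigma_0}$ and $\theta=\kappa q$, where $c_1$ is a small constant independent of $\sigma_0$.

Let $D$ be a $j$-cell and $\cE$ a nonempty set of base cells in $D$. Let $\|\cE\|$ be the number of dyadic squares in $D$ that contain an element of $\cE$. Let $S(\cE)$ be the sum of $\theta\xi_x-\theta^2/2$ over the sites of $\cE$. Define
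\[
T_D=\max_\cE\big(S(\cE)-4\|\cE\|-L^3\big)_+,\qquad Y_D=\min(T_D,|\cA\cap D|),\qquad Y(B)=\sum_{D\subset B}Y_D .
\]
Hoeffding's lemma gives $\E e^{S(\cE)}\le1$. There are at most $16^m$ sets with $\|\cE\|=m$, since each is described by listing the children present at each node of a quadtree. Hence $\E e^{T_D}\le1+e^{-L^3}$, and $\E\exp\sum_{D\subset B}T_D\le2$. This proves (a), because $T_D$ depends only on the environment, whose law under $Q$ is $\mathbb P$.

\medskip
\emph{Step 2: the mean of the test under $\tilde P$.} Condition on $\cF_j$ and write $\psi=\varphi^j$. Call a $\sqrt j$-cell \emph{flat} if $\psi$ oscillates by at most $1$ on it. Let $D'$ be the union of the flat $\sqrt j$-cells in $D$ that contain a site with $|\psi|\le j-\sqrt j$. We claim that
\begin{equation}\label{mean}
\tilde E[Y_D\mid\cF_j]\ge c\,m(D'),\qquad\text{where }m(D')=\sum_{x\in D'}p_j(\psi_x).
\end{equation}

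Let $\sigma_1=\sigma_0^4$ and $\sigma_{k+1}=\sigma_k^2$. Let $k^*$ be the last $k$ with $\sigma_{k+1}\le\sqrt j$, so that $j\le\sigma_{k^*}^8$. For $1\le k\le k^*$, a \emph{$k$-relay} is a $\sigma$-cell $U\subset D'$, with integer $\sigma\in[\sigma_k,\sigma_{k+1}]$, such that
\[
\sum_{x\in U}p_\sigma(\varphi^\sigma_x)\ge\exp(\sigma_k^{1/3}).
\]
Since $p_\sigma(\varphi^\sigma_x)$ is a martingale, the number $n_k$ of $k$-relays has mean at most $\sigma_k^2\exp(-\sigma_k^{1/3})m(D')$.

Let $\cE$ be the set of base cells that contain at least $qv_0$ contacts and lie in a $k$-relay for every $k\le k^*$. Take a dyadic square that contains an element of $\cE$ and has scale $\sigma>\sigma_2$. It contains a $k$-relay, where $k\le k^*$ is maximal with $\sigma_{k+1}\le\sigma$, and then $\sigma\le\sigma_k^8$. Therefore
\[
4\|\cE\|+L^3\one_{\cE\ne\emptyset}\le4\sigma_2|\cE|+5\sum_k\sigma_k^{24}n_k .
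\]
We have $S(\cE)\le qv_0|\cE|\le|\cA\cap D|$, so $Y_D\ge S(\cE)-4\|\cE\|-L^3\one_{\cE\neq\emptyset}$. Given the field, $S(\cE)$ has mean at least $\frac12\theta^2v_0|\cE|$. For large $\sigma_0$ we have $\frac12\theta^2v_0\ge4\sigma_2+1$, and hence
\[
\tilde E[Y_D\mid\cF_j]\ge E\big[|\cE|\bigm|\cF_j\big]-5m(D')\sum_k\sigma_k^{26}\exp(-\sigma_k^{1/3}).
\]
As $\sigma_1^{1/3}=\sigma_0^{4/3}$, the claim \eqref{mean} follows for a large $\sigma_0$ once we show that
\begin{equation}\label{Esize}
E\big[|\cE|\bigm|\cF_j\big]\ge e^{-C\sigma_0}m(D'),\qquad\text{with $C$ independent of $\sigma_0$.}
\end{equation}

Fix $x\in D'$ and $z\in[-1,1]$. The density of $\varphi_x^{\sigma_0}$ at $z$ is at least $e^{-C\sigma_0}p_j(\psi_x)$. Condition on $\varphi^{\sigma_0}_x=z$, and suppose by symmetry that $\psi_x\ge z$. Then $\varphi^\sigma_x$ is the sum of an affine function with values in $[-1,\sigma]$ and a Brownian bridge $-w_\sigma$. On $[\sigma_0,\sqrt j]$, the law of $w$ has density at most $2$ with respect to Brownian motion. A Gaussian random walk stays below $s\ge0$ for $m$ steps with probability at most $C(1+s)/\sqrt m$. So, except with probability $C\sum_k\sigma_k^{-1/2}$, for each $k\le k^*$ there is an integer $\sigma\in[\sigma_k,\sigma_{k+1}]$ with $\sigma_k^{0.4}\le w_\sigma\le\sigma/2$. At that scale $|\varphi^\sigma_x|\le\sigma-\sigma_k^{0.4}$.

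Now let $x'$ be in the $\sigma$-cell of $x$, where $\sigma_0\le\sigma\le\sqrt j$. By flatness and (K3), given $\cF_j$ the difference $\varphi^\sigma_{x'}-\varphi^\sigma_x$ has bounded mean, bounded variance and bounded covariance with $\varphi_x^{\sigma_0}$. Its mean and variance thus remain bounded after conditioning on $\varphi_x^{\sigma_0}=z$. By Markov's inequality, except with probability $Ce^{-cs^2}$, half of the sites of the cell have $|\varphi^\sigma_{x'}-\varphi^\sigma_x|\le s$. We use this with $s=\sigma_k^{0.4}/2$ for all integers $\sigma\in[\sigma_k,\sigma_{k+1}]$, and with a large constant $s$ for $\sigma=\sigma_0$.

By \eqref{p}, with probability at least $1/2$ the site $x$ then lies in a relay of every order, and the number of contacts in its base cell has mean at least $2qv_0$ given $\cF_{\sigma_0}$. The last statement fixes $c_1$. In that case the base cell belongs to $\cE$ with conditional probability at least $q$. Integrating over $z$, summing over $x$ and dividing by $v_0$ gives \eqref{Esize}.

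\medskip
\emph{Step 3: transfer to $Q$.} We have $Y_D\le Ct^{3/4}$. By \eqref{mean} and Lemma \ref{ent}(a), assertion (b) holds if its left side is restricted to flat cells. It remains to show that the $Q$-expected number of sites $x$ in non-flat cells with $|\psi_x|\le j$ is at most $Ct\cH$.

Write $\psi=\varphi^{j'}+\zeta$ with $j'=2.2L$. A $j'$-cell has side $\asymp t^{0.55}$, and a $\sqrt j$-cell has side $t^{o(1)}$. By Lemma \ref{ent}(b) with $s=t^{0.52}$, the field $\varphi^{j'}$ oscillates by at most $1/2$ on $\sqrt j$-cells, outside a set of expected size at most $t\cH$.

Let $\mathcal B_x$ be the event that $|\psi_x|\le j$ and that $\zeta$ oscillates by more than $1/2$ on the $\sqrt j$-cell of $x$. For $x'$ in that cell, $\zeta_{x'}-\zeta_x$ has variance at most $t^{-3/4+o(1)}$. By stationarity, its covariance with $\zeta_x$ is $-1/2$ times this variance. Conditioning on $\zeta_x$, and treating $|\zeta_x|>t^{0.6}$ separately, we get
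\[
P(\mathcal B_x\mid\cF_{j'})\le e^{-t^{0.7}}P(|\psi_x|\le j\mid\cF_{j'})+e^{-t^{1.1}}\le e^{-t^{0.7}}e^jp_{j'}(\varphi^{j'}_x)+e^{-t^{1.1}} .
\]
Apply Lemma \ref{ent}(a) on $j'$-cells with $M=Ct^{1.1}$ and $s=\sqrt t$, and then \eqref{crude}. This gives $\sum_xQ(\mathcal B_x)\le t\cH$.
\end{proof}

\subsubsection{Counting the large clusters}

\begin{lemma}\label{hot}
Let $J=2L^2$. There is a constant $R_0\ge1$ such that, for $e^\beta=R_0tL^2$,
\[
E_Q\#\big\{\text{blocks containing a site with }y_J\le0\big\}+\av{e^{-y}\one_{0\le y\le\sqrt J}}_J\le C\cH .
\]
\end{lemma}

\begin{proof}
Let $\chi(y)=\exp(-2y_+-c_*y_+^2)$, with $c_*\le1/4$ a small constant. Let $\delta\in(0,1)$, to be chosen later, and let $\tau_0\in[\delta L^2,L^2]$. Call a block \emph{hot} if $y_\tau(x)\le0$ for one of its sites and some $\tau\in[\tau_0,J]$. Let $N(\tau_0)$ be the $Q$-expected number of hot blocks, and set
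\[
I(\tau_0)=\int_{\tau_0}^J\av\chi_\tau d\tau+\av\chi_J .
\]
We prove three inequalities, in which $C_1$ depends on neither $\delta$ nor $R_0$, and $C_\delta$ does not depend on $R_0$:
\begin{align}
N(\tau_0)&\le C_1\big(I(\tau_0)+\cH\big),\label{i}\\
I(\tau_0)&\le C_1\big(\av\chi_{\tau_0}+\lambda([\tau_0,J])+\cH\big),\label{ii}\\
\lambda([\tau_0,J])&\le C_\delta\big(N(\tau_0)/R_0+\cH\big).\label{iii}
\end{align}

\emph{Proof of \eqref{i}.} Fix $\omega\in[0,1)$ and use scales in $\omega+\Z$. Take $i_1\in[J+8L,J+8L+1)$. By Lemma \ref{ent}(b), the expected number of blocks in which $e^{i_1/4}|\nabla\varphi^{i_1}|$ exceeds $t$ somewhere is at most $C\cH$. By Lemma \ref{cover}, every other hot block contains an $i$-cell $B$, with $\tau_0-1<i<i_1$, such that
\[
G_i(B)\ge\max\Big(e^{(i-J)/8},\,c\max_By_{i+1}\Big).
\]
By \eqref{G}, if $c_*$ is small, the conditional probability of this event given $\cF_{i+1}$ is at most $C\exp(-ce^{(i-J)/4})|B|^{-1}\sum_{x\in B}\chi(y_{i+1}(x))$. We apply Lemma \ref{ent}(a) and average over $\omega$, obtaining
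\[
N(\tau_0)\le C\cH+C\int_{\tau_0}^{J+8L+1}\exp(-ce^{(\tau-J)/4})\av\chi_\tau d\tau .
\]
For $\tau>J$, take a $C^2$ function $\tilde\chi\asymp\chi$ that equals $\chi$ outside $[0,1]$. For $C_2$ large, $V=e^{-C_2(\tau-J)}\tilde\chi$ satisfies $\cL V\ge cV_y^2$. Lemma \ref{ito} gives $\av\chi_\tau\le Ce^{C_2(\tau-J)}(\av\chi_J+H)$, and \eqref{i} follows.

\emph{Proof of \eqref{ii}.} For $y<0$ we have $\cL\chi=1/2$. For $y>0$ we have $\cL\chi=(\frac12(1+2c_*y)^2-c_*)\chi$. Thus $\cL\chi\ge\frac1{32}\chi_y^2+\frac18\chi$, while $\chi_y(0+)=-2$. Apply Lemma \ref{ito}.

\emph{Proof of \eqref{iii}.} Let $w(j,\cdot)$ be a smooth bump of mass $1$ on $[\beta-2\sqrt j,\beta-\sqrt j]$, with height at most $Cj^{-1/2}$ and bounded derivatives. For $\tau\ge j$, let $w$ solve $w_\tau=\frac12w_{yy}$ on $y>0$, with $w(\tau,0)=0$. Recall that $\beta\sim L$. From the method of images and the bound $|g_s'(z)|\le C/z^2$,
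\[
L^2(|w|+|w_y|)\le C(1+y)^2\ \text{ for }\tau\ge j,\qquad L^2w_y(\tau,0)\ge c_\delta\ \text{ for }\tau\in[\delta L^2,J].
\]
(For $y\ge\beta/2$ the first bound only says that $w$ and $w_y$ are bounded.) Put
\[
V=e^{-y}\big(L^2w-c_\delta(1-e^{-y/2})\big)\one_{y\ge0}.
\]
For $y>0$ we have $\cL V=\frac18c_\delta e^{-3y/2}\ge c\,c_\delta V_y^2$. Moreover $V_y(\tau,0+)\ge c_\delta/2$ on $[\tau_0,J]$.

Start following a site $x$ at the first time in $[\tau_0,J]$ at which $y_\tau(x)=0$, if there is one. Stop at the first time $\tau\le\tau_0$ at which $y_\tau(x)\le0$, or at time $j$ if this comes earlier. The local time collected is exactly that of $[\tau_0,J]$, and every site that we follow lies in a hot block. The function $V$ vanishes at the start, and also at the end unless the end is at time $j$. At time $j$, \eqref{p} gives
\[
e^{-j/2}V\le CL^2e^{-\beta}p_j(\varphi^j_x)\one_{|\varphi^j_x|\le j-\sqrt j},
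\]
and $L^2e^{-\beta}=1/(R_0t)$. Lemma \ref{ito}, followed by both parts of Lemma \ref{test}, now yields
\[
\frac{c_\delta}2\lambda([\tau_0,J])\le\frac C{R_0t}\Big(E_Q\sum_{B\text{ hot}}Y(B)+t\cH\Big)+C_\delta H\le\frac C{R_0}N(\tau_0)+C_\delta\cH .
\]

\emph{Conclusion.} Choose $R_0=2C_1^2C_\delta$. The three inequalities give
\[
I(\tau_0)\le2C_1\av\chi_{\tau_0}+C_\delta'\cH=-2C_1I'(\tau_0)+C'_\delta\cH .
\]
Integrating this over $[\delta L^2,L^2]$, and using it once more at $\delta L^2$, we get
\[
I(L^2)\le2C_\delta'\cH+2C_1e^{-(1-\delta)L^2/2C_1}\av\chi_{\delta L^2}.
\]
For large $\tau$ we have $\chi(y_\tau(x))\le C\sqrt\tau\,e^\tau p_\tau(\varphi_x^\tau)$, so \eqref{crude} gives $\av\chi_\tau\le e^{2\tau}(E_Q|\cA|+H)$. Fix $\delta$ so small that $2\delta<(1-\delta)/4C_1$. Since $e^{-cL^2}\le t^{-2}$, we obtain $I(L^2)\le C\cH$. Then \eqref{i} and \eqref{iii} give $N(L^2)+\lambda([L^2,J])\le C\cH$. This bounds the first term in the lemma.

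For the second term, choose $\tau_*\in[L^2,L^2+1]$ with $\av\chi_{\tau_*}\le C\cH$. Put
\[
U=2e^{-y_+}\int_{y_+}^\infty g_{\tau-\tau_*+1}(z)dz,\qquad V=U+U^2 .
\]
For $y>0$ we have $\cL U=0$ and $|U_y|\ge U$. By \eqref{ident}, $\cL V\ge\frac12U_y^2\ge cV_y^2$. Also $\cL V=1$ for $y<0$, $V_y(\tau,0+)\ge-C$, and $V(\tau_*,\cdot)\le C\chi$. Lemma \ref{ito} gives $\av V_J\le C\cH$. Finally $V(J,y)\ge ce^{-y}$ on $[0,\sqrt J]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Apply Lemma \ref{tail} at scale $j$, with $\beta=2\sqrt j$. By \eqref{p}, the zone $0\le y\le\sqrt j$ on its right side contributes at most a constant times the left side of Lemma \ref{test}(b) with $\mathcal R=\Lambda'$. The sites with $y_j<0$ are also counted there. Since $e^{j/2}\le t$ and $e^{2\sqrt j}\le t$, \eqref{crude} gives
\[
E_Q|\cA|\le CE_Q\sum_BY(B)+Ct\cH .
\]
By Lemma \ref{test}(a) we may replace $Y(B)$ by $\min(Y(B),t)$. Now take $J$ and $\beta$ as in Lemma \ref{hot}. The blocks that contain a site with $y_J\le0$ contribute at most $Ct\cH$. For the others we use Lemma \ref{ent}(a) with $\tau=J$ and $M=t$, together with $Y(B)\le|\cA\cap B|$. They contribute at most
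\[
CE_Q\sum_xp_J(\varphi^J_x)\one_{y_J(x)\ge0}+CtH .
\]
By Lemmas \ref{tail} and \ref{hot}, this is at most $Ce^\beta J^{-1/2}\cH\le CtL\cH$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}\label{lower}

Let $n=\lceil At\rceil$, where the constant $A\ge1$ is chosen last. Set
\[
x_*=\log(tn^{3/2}),\qquad u=n-x_*,\qquad\cA^+=\{x:\varphi_x\le a\}.
\]
Call the $0.99n$-cells \emph{small cells}. Let $S_x$ be a square centred at $x$ whose side is, up to $O(1)$, half that of a small cell. Let $\bar\varphi_x$ be the value at $x$ of the harmonic extension of $\varphi$ from the outer boundary of $S_x$.

\subsubsection{A field with finite range}

In the next lemma, the field is $\varphi^\sigma=u+\int_\sigma^nK_s^{1/2}dW_s$, and $\varphi=\varphi^0$.

\begin{lemma}\label{cell}
There is $c_0>0$, and for every $\epsilon>0$ there is $R<\infty$, such that the following holds for every $A$, all $t\ge t_0(A,\epsilon)$ and every $n$-cell $\mathsf B$.
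\begin{enumerate}
\item[(a)] $P(|\cA\cap\mathsf B|\ge c_0tL)\ge c_0$.
\item[(b)] With probability at least $1-\epsilon$: every small cell in $\mathsf B$ contains at most $Rt$ sites of $\cA^+$; $|\cA^+\cap\mathsf B|\le tL^3$; and $\bar\varphi_x\ge0.89n$ for all $x\in\mathsf B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a site and put $X_\sigma=\sigma-\varphi_x^\sigma$, so that $X_n=x_*$. For a functional $f\ge0$ of the path on $[\sigma,n]$, Girsanov's formula reads
\begin{equation}\label{girs}
e^{(n-\sigma)/2}Ef=e^{x_*}\hat E[e^{-X_\sigma}f],
\end{equation}
where $X$ is a standard Brownian motion under $\hat P$. Recall that a Brownian bridge of duration $s$, whose ends are at distances $d$ and $d'$ below a straight line, stays below it with probability $1-e^{-2dd'/s}$.

In both parts we count sites according to an event concerning their own path. Let $\pi_\sigma$ be the probability of that event given $\cF_\sigma$, and let $\cN_B$ be the count in $B$. Two sites at distance more than $r_\sigma$ evolve independently given $\cF_\sigma$. Group the pairs of sites by the largest integer $\sigma\le n$ for which this holds, and use the Cauchy--Schwarz inequality. For the $m$-cells $B\subset\mathsf B$, this gives
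\begin{equation}\label{second}
\sum_BE\cN_B^2\le C\sum_{0\le\sigma\le\min(n,m+C)}e^{(n-\sigma)/2}E\big[(e^{\sigma/2}\pi_\sigma)^2\big].
\end{equation}

(a) Count the contacts whose path $X$ stays below the straight line $\bar\beta$ with $\bar\beta_0=L$ and $\bar\beta_n=x_*+1$. By \eqref{girs}, $E\cN_{\mathsf B}\asymp e^{x_*}Ln^{-3/2}=tL$. Write $d=\bar\beta_\sigma-X_\sigma$. The bridge formula gives
\[
e^{\sigma/2}\pi_\sigma\le Ce^{X_\sigma}(1+d)L(1+\sigma)^{-3/2},
\]
\[
\hat E\big[(1+d)^2e^{-d};\,X\le\bar\beta\text{ on }[\sigma,n]\big]\le C(1+n-\sigma)^{-3/2}.
\]
By convexity $n^{\sigma/n}\le1+\sigma$, so $e^{\bar\beta_\sigma}\le Ct(1+\sigma)^{3/2}$. Now \eqref{girs} and \eqref{second} yield
\[
E\cN_{\mathsf B}^2\le Ce^{x_*}tL^2\sum_\sigma(1+\sigma)^{-3/2}(1+n-\sigma)^{-3/2}\le C(tL)^2 .
\]
The Paley--Zygmund inequality proves (a).

\medskip
(b) Let $M$ be a large constant, $\beta=x_*+M$, $y=\beta-X_\sigma$ and $s=\sigma+2L^2$. Put
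\[
V(\sigma,y)=e^{11}(n/s)^{3/2}\,y\,e^{-y-y^2/2s},\qquad\text{so that }\cL V=0 .
\]
For $0\le\sigma\le n$ we have $V(\sigma,10)>1$, and $-V_y\ge0.9V$ when $y\ge10$. Hence there is a unique $\mathsf y_\sigma>10$ with $V(\sigma,\mathsf y_\sigma)=1$, and $\mathsf y_\sigma\le2L$. At this point $V_\sigma/V\in[-3/(2s),0]$. So the barrier $\beta_\sigma=\beta-\mathsf y_\sigma$ is increasing in $\sigma$ and $1$-Lipschitz. With $d=\beta_\sigma-X_\sigma=y-\mathsf y_\sigma\ge0$,
\begin{equation}\label{Vd}
\exp(-d-d/L-d^2/4L^2)\le V\le e^{-0.9d}.
\end{equation}
Kill a site at the first time $T$ at which its path reaches the barrier. Initially $y=M$, and $V(n,M)\le CMe^{-M}$. Define
\[
\nu_\sigma=e^{(n-\sigma)/2}E[V^{3/2};\text{ alive at }\sigma].
\]

\emph{Few sites come near the barrier.} By \eqref{ident}, $\cL V^{3/2}\ge cV^{3/2}$ while the site is alive. Therefore
\[
\nu_\sigma\le e^{-c}\nu_{\sigma-1}+E\big[e^{(n-T)/2};\,T\in[\sigma-1,\sigma)\big].
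\]
Sum this over integers $\sigma$, use $V^{3/2}\le V$, and apply optional stopping to $e^{(n-\sigma)/2}V$. We get
\begin{equation}\label{nu}
\sum_{\sigma=0}^n\nu_\sigma\le CV(n,M)\le CMe^{-M}.
\end{equation}
Suppose that some site of $\mathsf B$ is killed, and apply Lemma \ref{cover} at the first such time, with $i_1=n$. We find an $i$-cell $B$, all of whose sites are alive at time $i+1$, with $G_i(B)\ge c\max_Bd$, where $d$ is evaluated at time $i+1$. By \eqref{Vd}, $e^{-cd^2}\le CV^{3/2}$. So \eqref{G} and \eqref{nu} show that some site of $\mathsf B$ is killed with probability at most $CMe^{-M}$. Fix $M$ so that this is at most $\epsilon/4$.

\emph{Moments of the count.} Count the sites of $\cA^+$ that are never killed. Such a site ends with $V\ge V(0,\beta+a)\ge c_M/(tL^2)$. The martingale property gives
\begin{equation}\label{pi2}
e^{\sigma/2}\pi_\sigma\le C_MtL^2V .
\end{equation}
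In particular $E\cN_{\mathsf B}\le C_MtL^2$, so $\cN_{\mathsf B}\le tL^3$ with probability $1-o(1)$.

We claim that
\begin{equation}\label{pi1}
(e^{\sigma/2}\pi_\sigma)^2\le C_Mt^2V^{3/2}\qquad\text{for integers }\sigma\le\sqrt n .
\end{equation}
For $d\ge L$ this follows from \eqref{pi2} and \eqref{Vd}. For $d\le L$, it is enough by \eqref{Vd} to show that $e^{\sigma/2}\pi_\sigma\le C_Mt(1+d)^2e^{-d}$. In this range of $\sigma$ we have $\mathsf y_\sigma\asymp L$, so $e^{\beta_\sigma}\asymp e^Mts^{3/2}/L$ and $L\le\beta_\sigma\le3L$. The case $\sigma=0$ follows at once. For $\sigma\ge1$, a counted path stays below the constant $\beta_\sigma$ on $[0,\sigma]$, so
\[
e^{\sigma/2}\pi_\sigma\le e^{\beta_\sigma-d}\int_{-a}^{\beta_\sigma}e^{-z}g_\sigma(X_\sigma-z)\min\Big(1,\frac{CdL}\sigma\Big)dz .
\]
We check that the integral is at most $C(1+d)^2Ls^{-3/2}$. This is clear if $\sigma\ge L^2$. If $\sigma\le L^2$, the required bound is $C(1+d)^2L^{-2}$, which is trivial for $d\ge L/4$. For $d\le L/4$, the part $z\ge L/2$ contributes at most $e^{-L/2}$. On the rest $X_\sigma-z\ge L/4$, so that $g_\sigma(X_\sigma-z)/\sigma\le CL^{-3}$. This proves \eqref{pi1}.

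For $\sqrt n\le\sigma\le0.99n+C$ we use \eqref{pi2} and a direct bound on $\nu_\sigma$. Under $\hat P$, the density of $y$ killed at $0$ is at most $CMyn^{-3/2}$. Also $e^{x_*-X_\sigma}V\le C(n/\sigma)^{3/2}y$. Hence
\[
\nu_\sigma\le C_M\sigma^{-3/2}\int_{\mathsf y_\sigma}^\infty y^2V^{1/2}dy\le C_ML^2\sigma^{-3/2}.
\]
Inserting these bounds and \eqref{nu} into \eqref{second}, we find for the small cells
\[
\sum_BE\cN_B^2\le C_Mt^2(1+L^6n^{-1/4}).
\]
So some small cell has $\cN_B>Rt$ with probability at most $C_M/R^2$. Fix $R$ so that this is at most $\epsilon/4$.

\emph{Harmonic averages.} By (K1), the covariance of $\varphi$ at two sites $x',x''$ of the boundary of $S_x$ is at most $n-4\log(1+|x'-x''|)+C$. The harmonic measure of a boundary site is at most $Ce^{-0.99n/4}$. Thus $\bar\varphi_x$ has mean $u$ and variance at most $0.01n+C$, and $P(\bar\varphi_x<0.89n)\le e^{-0.6n}$. A union bound over the $Ce^{n/2}$ sites of $\mathsf B$ completes the proof.
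\end{proof}

\subsubsection{Return to the free field}

Let $N_*\asymp|\Lambda|e^{-n/2}$ be the number of $n$-cells. The events of Lemma \ref{cell} have a dependency graph of bounded degree. By independence along a sublattice of cells, there is $c_2>0$, independent of $\epsilon$ and $A$, such that
\[
P(|\cA|\le c_2tLN_*)\le e^{-c_2N_*}.
\]
We use the Lov\'asz local lemma \cite{AS} in the following form: if $N_*$ events have probability at most $\epsilon$ and a dependency graph of degree at most $D$, with $(1-2\epsilon)^D\ge1/2$, then none occurs with probability at least $(1-2\epsilon)^{N_*}$. Fix $\epsilon$ so small that this applies and $1-2\epsilon\ge e^{-c_2/2}$. This fixes $R$.

Let $\Omega_0$ be the event that $|\cA|\ge c_2tLN_*$ and that the event of Lemma \ref{cell}(b) holds in every $n$-cell. For the field of that lemma, $\Omega_0$ has probability at least $e^{-c_2N_*}$ in large volumes.

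The covariance $K_{\le n}=\int_0^nK_\sigma d\sigma$ is at most the full covariance $K_{\le\infty}$. So the Gaussian density for $K_{\le\infty}$ is pointwise at least $(\det K_{\le n}/\det K_{\le\infty})^{1/2}$ times that for $K_{\le n}$. At the eigenvalue $\mu$, the ratio of the two covariances is at least $c\min(1,e^{n/2}\mu)$, because $F(0)>0$. By (K2) it is also at least $1-C(e^{n/2}\mu)^{-2}$. Summing the logarithms over the spectrum shows that the ratio of determinants is at least $e^{-CN_*}$.

For the free field we therefore have $P(\varphi+u\in\Omega_0)\ge e^{-CN_*}$. The constant shift $u$ on $\Lambda$ has squared Cameron--Martin norm $O(u^2|\Lambda|^{1/2})$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{Omega}
P(\Omega_0)\ge P(\varphi+u\in\Omega_0)^2e^{-o(|\Lambda|)}\ge e^{-CN_*-o(|\Lambda|)} .
\end{equation}

\subsubsection{Adding the disorder}

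Let $\Omega$ be the event that $\bar\varphi_x\ge0.89n$ for every $x$, and that
\begin{equation}\label{constraint}
\sum_{x\in\cA^+\cap B}(1+|\log\gamma_x|)\le n/400\qquad\text{for every small cell }B.
\end{equation}
Let $Z^*\le Z_\Lambda$ be the partition function restricted to $\Omega$. Then $\E Z^*=\tilde E[e^{\ell|\cA|};\Omega]$.

We may assume that $\alpha\le2$ in \eqref{mom}. Under $\tilde P$, given the field, the variables $|\log\gamma_x|$ are independent and have bounded moments of order $\alpha$. Fix $A$ so large that, on $\Omega_0$, the sum in \eqref{constraint} has conditional mean at most $n/800$. The von Bahr--Esseen inequality \cite{vBE} states that $E|\sum\eta_i|^\alpha\le2\sum E|\eta_i|^\alpha$ for independent centred $\eta_i$. It shows that \eqref{constraint} fails in $B$ with conditional probability at most $C|\cA^+\cap B|n^{-\alpha}\le1/2$. On $\Omega_0$, the conditional probability of $\Omega$ is thus at least $\exp(-CtL^3n^{-\alpha}N_*)\ge e^{-N_*}$. With \eqref{Omega},
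\begin{equation}\label{ann}
\log\E Z^*\ge(c_2\ell tL-C_3)N_*-o(|\Lambda|).
\end{equation}

It remains to compare $\E\log Z^*$ with $\log\E Z^*$. Assume $0<\ell\le1$ and fix a site $x$. Write $Z^*=Z_0+Z_1$, according to whether $\varphi_x>a$ or $\varphi_x\le a$. The term $Z_0$ does not depend on $e_x$. We claim that, for every environment,
\begin{equation}\label{ratio}
Z_1\le e^{-n/3}Z_0 .
\end{equation}
Condition on the field outside $S_x$. We may assume that $\bar\varphi_x\ge0.89n$, since otherwise both contributions vanish. Then $\varphi_x$ is Gaussian with mean $\bar\varphi_x$ and variance $0.99n+O(1)$, so $\varphi_x\le a$ has probability at most $e^{-0.39n}$. The event $\Omega$ is increasing in the field. By the FKG inequality \cite{FKG} for the free field in $S_x$, conditioning on $\Omega$ can only decrease this probability. Finally, $S_x$ meets at most four small cells. On $\Omega$, the total weight of the contacts in $S_x$ therefore lies in $[e^{-n/100},e^{n/100}]$. This proves \eqref{ratio}.

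Order the sites and let $\rho_x=\E[Z^*\mid e_{\le x}]/\E[Z^*\mid e_{<x}]$. Then $\E\rho_x=1$, and \eqref{ratio} gives $|\rho_x-1|\le e^{-n/3}$. Hence $\E\log\rho_x\ge-e^{-2n/3}$, and
\[
\E\log Z^*=\log\E Z^*+\sum_x\E\log\rho_x\ge\log\E Z^*-e^{-2n/3}|\Lambda| .
\]
Choose $t$ with $c_2\ell tL=C_3+1$. By \eqref{ann},
\[
\fq\ge ce^{-n/2}-e^{-2n/3}\ge e^{-At}.
\]
Since $t\asymp1/(\ell|\log\ell|)$, this proves Theorem \ref{main}(b). \qed

\subsection{Proofs of Corollary \ref{cor} and Remark \ref{remark}.1}\label{last}

If $\ell\le0$, then $0\le\fq\le\fa\le0$. If $\ell>0$, replace $e_x$ by $\min(e_x,M)$, with $M$ so large that the annealed parameter stays positive. This decreases $\fq$. After an affine normalisation, the new environment satisfies \eqref{min} and \eqref{mom}. Theorem \ref{main}(b) and monotonicity in $h$ give $\fq>0$. By convexity, $\fq(\ell)/\ell\le\partial_\ell\fq(\ell)\le\fq(2\ell)/\ell$, which proves the second assertion of the corollary.

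For the remark, take $s=1/\ell$ and replace $\gamma_x$ by $1$ wherever $\gamma_x>e^s$. A contact now has mean weight at most $e^\ell(1-\ell+e^{-1/\ell})$, which is at most $1$ for small $\ell$. So the modified model has nonpositive free energy. The modification lowers the free energy by at most $\E[\log\gamma_0;\gamma_0>e^s]\le se^{-s}$. Hence $\fq\le\ell^{-1}e^{-1/\ell}$. Laws with $\E[\gamma_0;\gamma_0>e^s]=1/s$ for large $s$ satisfy the moment bound in \eqref{mom} for every $\alpha<1$. \qed

\begin{thebibliography}{99}
\bibitem{AS} N.~Alon and J.~Spencer. \emph{The Probabilistic Method}, Chapter 5. Wiley.
\bibitem{vBE} B.~von Bahr and C.-G.~Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36, 1965.
\bibitem{BG} N.~Barashkov and M.~Gubinelli. A variational method for $\Phi^4_3$. \emph{Duke Math. J.} 169, 2020.
\bibitem{Bau} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157, 2013. arXiv:1206.2212.
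\bibitem{BV} E.~Bolthausen and Y.~Velenik. Critical behavior of the massless free field at the depinning transition. \emph{Comm. Math. Phys.} 223, 2001.
\bibitem{BD} M.~Bou\'e and P.~Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26, 1998.
\bibitem{Bra} M.~Bramson. Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31, 1978.
\bibitem{Choi} S.~Choi. Wetting transition of the two-dimensional solid-on-solid model with quenched disorder. arXiv:2610.01157.
\bibitem{CM} L.~Coquille and P.~Mi\l o\'s. A note on the discrete Gaussian free field with disordered pinning on $\Z^d$, $d\ge2$. \emph{Stochastic Process. Appl.} 123, 2013. arXiv:1207.5983.
\bibitem{CHL} A.~Cortines, L.~Hartung and O.~Louidor. The structure of extreme level sets in branching Brownian motion. \emph{Ann. Probab.} 47, 2019. arXiv:1703.06529.
\bibitem{FKG} C.~Fortuin, P.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22, 1971.
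\bibitem{GL1} G.~Giacomin and H.~Lacoin. Pinning and disorder relevance for the lattice Gaussian free field. \emph{J. Eur. Math. Soc.} 20, 2018. arXiv:1501.07909.
\bibitem{GL2} G.~Giacomin and H.~Lacoin. The disordered lattice free field pinning model approaching criticality. \emph{Ann. Probab.} 50, 2022. arXiv:1912.10538.
\bibitem{GLT} G.~Giacomin, H.~Lacoin and F.~L.~Toninelli. Marginal relevance of disorder for pinning models. \emph{Comm. Pure Appl. Math.} 63, 2010.
\bibitem{Lac} H.~Lacoin. Pinning and disorder relevance for the lattice Gaussian free field II: the two dimensional case. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52, 2019. arXiv:1512.05240.
\bibitem{LacSOS} H.~Lacoin. Solid-on-solid interfaces with disordered pinning. \emph{Comm. Math. Phys.} 383, 2021.
\bibitem{Tal} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
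\end{thebibliography}

\end{document}
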